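\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Law of large numbers for random walks in dynamic random environments without ellipticity or uniform mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $\Z^d$-valued random walk in a dynamic random environment has an asymptotic velocity, in any dimension and without ellipticity or monotonicity, under any one of three hypotheses: cone-mixing at a single scale, a spectral gap, or approximation by finite-range functions of independent noise with errors summable over dyadic scales. The velocity takes finitely many values, and is deterministic when the walk is uniformly elliptic in one direction. The proof uses a Doeblin-type estimate instead of regeneration. It also removes the moment and decay hypotheses from the theorem of den Hollander, dos Santos and Sidoravicius. We show that the summability condition is optimal. We also show that polynomial decoupling in time, which suffices for elliptic walks when $d=1$, does not suffice when $d\ge2$, whatever the exponent.
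\end{abstract}

\section{Introduction}

\subsection{Background}

A \emph{random walk in dynamic random environment} is a walk whose jumps are governed by a random field that evolves in time. The first question about it is whether it satisfies a law of large numbers (LLN). Stationarity and ergodicity of the field are not enough \cite{BHT}, so some mixing has to be assumed.

Avena, den Hollander and Redig \cite{AHR}, adapting a regeneration scheme of Comets and Zeitouni \cite{CZ}, proved a LLN for elliptic walks under \emph{cone-mixing}: uniformly in the past, the field inside a distant space-time cone is close to equilibrium. Den Hollander, dos Santos and Sidoravicius \cite{HSS} treated non-elliptic walks. They need the walk to be able to pause, the mixing to survive conditioning on the pause, and a moment bound on the exit time from a cone. For elliptic walks, further results were obtained by Redig and V\"ollering \cite{RV} and by Bethuelsen and V\"ollering \cite{BV1,BV2}. The latter require uniformity only over what can be observed along a path.

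\subsection{Uniform vs.\ non-uniform mixing}

Many environments, such as the supercritical contact process and the East model, are not cone-mixing. General results for them are one-dimensional. Blondel, Hil\'ario and Teixeira \cite{BHT} assume that boxes of size $5r$ separated by a time $r$ have covariance $O(r^{-\alpha})$, and prove a LLN for nearest-neighbor walks on $\Z$ when $\alpha>8$. Allasia \cite{Al} does so for uniformly elliptic finite-range walks on $\Z$ when $\alpha>11$. For $d\ge2$, the results outside the scope of \cite{BV1,BV2} that we know of are perturbative, as in \cite{ABF} for environments with a spectral gap, or tied to a particular class of models \cite{Be,BH,BV3}.

The natural guess is that polynomial decoupling implies a LLN in every dimension. We show that this is false, even for uniformly elliptic walks and superpolynomial decay. On the other hand, we show that the two usual \emph{reasons} for decoupling do imply a LLN in every dimension. One is a spectral gap. The other is a coupling with finite-range functions of independent noise. There any exponent $\alpha>0$ is enough, and we find the exact threshold. Neither result needs ellipticity for the existence of the velocity, and the same method improves the results under uniform mixing.

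\subsection{Outline}

Section~\ref{s:mot} explains the idea. Section~\ref{s:model} defines the model and Section~\ref{s:res} states the three theorems. Section~\ref{s:prep} contains two facts from ergodic theory. The theorems are proved in Sections~\ref{s:p1}--\ref{s:p3}. Section~\ref{s:ex} gives applications and describes what remains open.

\section{Motivation}\label{s:mot}

Regeneration rests on a \emph{lower} bound: some prescribed behavior of the walk must have positive probability. We use an \emph{upper} bound. In $L$ steps the walk can reach $O(L^d)$ sites. If the environment after time $L$ is nearly independent of the past, then an event of probability $p$ has, as seen from the walk, probability at most $O(L^d)p$ plus the mixing error. So the walk cannot settle in a very rare part of the environment. This is a version of Doeblin's condition \cite{Do} and, as for Markov chains, it leaves room for only finitely many ergodic classes.

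When mixing is not uniform, the walk might seek out the places where it fails. A spectral gap prevents this because exponential decay beats the factor $L^d$. With finite-range approximations, we locate a possible failure at scale $r$ by the position of an auxiliary walk a time of order $r$ earlier. This position is independent of the failure, so each scale costs its own error probability and no entropy factor.

\section{Model setting}\label{s:model}

\subsection{Notation and setup}

Let $(\Omega,\cF,\P)$ carry a measurable action $(\theta_{x,n})$ of $\Z^d\times\Z$. A point $\omega\in\Omega$ contains both the environment and the extra randomness used by the walk. Given a measurable $J\colon\Omega\to\Z^d$, put $J(x,n):=J\circ\theta_{x,n}$ and
\[
Z_0:=0,\qquad Z_{n+1}:=Z_n+J(Z_n,n).
\]
The walk started from $(x,n)$ is $x+Z\circ\theta_{x,n}$. For a continuous-time walk, $J(x,n)$ is the displacement during $(n,n+1]$. We write $|\cdot|$ for the supremum norm, and $\Delta_k:=\{(x,t)\colon |x|\le2^k,\ |t|\le2^k\}$. Constants $c,C\in(0,\infty)$ may change from line to line.

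\subsection{Structural assumptions}

\begin{itemize}
\item[(S1)] {\bf (Stationarity)}\\ Every $\theta_{x,n}$ preserves $\P$.
\item[(S2)] {\bf (Finite speed)}\\ There is an $m\in\N$ such that $\sum_kf_k<\infty$, where $f_k$ is the probability that some walk started in $\Delta_k$ moves farther than $m2^k$ from its starting site within $2^k$ steps.
\end{itemize}
Assumption (S2) is trivial when $|J|\le m$. By the Borel--Cantelli lemma it implies $Z_n=O(n)$ a.s. Let
\[
\mathcal C:=\{(x,t)\colon t\ge0,\ |x|\le mt\},\qquad
\cZ:=(Z\circ\theta_{x,t})_{(x,t)\in\mathcal C},\qquad \cZ_n:=\cZ\circ\theta_{Z_n,n}.
\]
Thus $\cZ$ is the family of all walks started in a cone, and $\cZ_n$ is that family as seen from the walk at time $n$. We denote the law of $\cZ$ by $\nu$.

\section{Main results}\label{s:res}

\subsection{Law of large numbers}

Only \emph{one} of the following three hypotheses is needed.

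\begin{itemize}
\item[(M1)] {\bf (Cone-mixing at one scale)}\\
There are $L,R\in\N$ and $\phi<1$ such that, for all $n\ge0$ and all $A\in\sigma(\cZ\circ\theta_{x,L}\colon|x|\le R)$,
\[
\P\big(\theta_{Z_n,n}\omega\in A\ \text{ or }\ |Z_{n+L}-Z_n|>R\ \big|\ Z_0,\dots,Z_n\big)\le\P(A)+\phi\quad\text{a.s.}
\]
\item[(M2)] {\bf (Spectral gap)}\\
$\omega=(\eta,Y)$, where $Y=(Y_n)_{n\in\Z}$ is i.i.d.\ and independent of $\eta$, and $\eta$ is a stationary translation-invariant Markov process whose marginal $\mu$ and semigroup $(P_t)$ satisfy, for some $\gamma>0$,
\[
\|P_tg-\mu(g)\|_{L^2(\mu)}\le Ce^{-\gamma t}\|g\|_{L^2(\mu)}\qquad\forall\,g\in L^2(\mu).
\]
The field $J(\cdot,n)$ is a function of $\eta_{[n,n+1]}$ and $Y_n$, and $|J(\cdot,n)|\le N_n$ for an integer $N_n=N(Y_n)$ with $\E N_0^d<\infty$.
\item[(M3)] {\bf (Summable approximation)}\\
$\omega=(\omega_n)_{n\in\Z}$ is an i.i.d.\ sequence, and space shifts act on each $\omega_n$ separately. There are $\Z^d$-valued functions $J_k$ of $(\omega_n)_{|n|\le2^k}$ such that
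\[
\sum_k\eps_k<\infty,\qquad \eps_k:=\P\big(J_k\circ\theta_{x,t}\ne J(x,t)\text{ for some }(x,t)\in\Delta_k\big).
\]
\end{itemize}

\begin{theorem}\label{t:1}
Assume {\rm(S1)--(S2)} and one of {\rm(M1)--(M3)}. Then $V:=\lim_{n\to\infty}Z_n/n$ exists a.s.\ and takes finitely many values. It is deterministic in each of the following cases.
\begin{itemize}
\item[(a)] We can write $\omega=(\xi,Y)$, with $Y$ i.i.d.\ and independent of $\xi$, so that $J(\cdot,n)$ is a function of $(\xi,Y_n)$. There are $\kappa>0$ and $e\in\Z^d$, $|e|\le m$, such that $\P(J(x,n)=e\mid\xi)\ge\kappa$ for all $(x,n)$, and $\P$ is ergodic under $\theta_{e,1}$.
\item[(b)] $d=1$, the map $x\mapsto x+J(x,0)$ is non-decreasing, and $\P$ is ergodic under the space-time shifts.
\end{itemize}
\end{theorem}

\noindent\textbf{Remark 1:} Under (M2) or (M3) every $\theta_{e,1}$ is mixing, so the ergodicity in (a) and (b) is automatic.

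\medskip\noindent\textbf{Remark 2:} Suppose that $|J|\le m$ and take $R=mL$. The events in (M1) then depend only on $J$ in $\mathcal C\cap\{t\ge L\}$. So (M1) holds as soon as the cone-mixing coefficient of \cite{AHR}, or its path version in \cite{BV1,BV2}, is less than $1$ for one $L$ and a wide enough cone. No pause and no conditioning on a pause are involved.

\subsection{Conditional cone-mixing}\label{s:cond}

We next improve the main theorem of \cite{HSS} in its own setting, which we recall. There $\xi$ is a translation-invariant Markov process with a translation-invariant equilibrium $\mu$, and $Y$ is an independent i.i.d.\ sequence. Their joint law is $\P_\eta$ when $\xi_0=\eta$, their filtration is $(\cF_t)$, and $\theta_L$ is the time shift. The walk is $W=W_0+\theta_{W_0}Z$, with $Z$ c\`adl\`ag and adapted, and $\bar\mu$ is the law of $\theta_{W_0}\xi_0$ under $\P_\mu$. Fix $m>0$, put $\mathcal D:=\{\|Z_t\|_1\le mt\ \forall\,t\ge0\}$, and let $\mathcal G$ be generated by $\xi$ in the enlarged cone $\{\|x\|_1\le mt+R\}$.

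We use the assumptions (A1)--(A3) of \cite{HSS} only through the following consequences (see \cite[Sections 3.2 and 6.1]{HSS}).
\begin{itemize}
\item[(P1)] The law of $W-W_0$ under $\P_\mu$ is that of $Z$ under $\P_{\bar\mu}$.
\item[(P2)] Under $\P_{\bar\mu}$, $(Z_{n+t}-Z_n)_{t\ge0}=\theta_{Z_n}\theta_nZ$ a.s.\ for $n\in\N$, and the law of $\theta_{Z_n}\xi_n$ is absolutely continuous w.r.t.\ $\bar\mu$.
\item[(P3)] $\mathcal D$ and $1_{\mathcal D}Z$ are measurable w.r.t.\ $\mathcal G\vee\sigma(Y)$.
\end{itemize}

\begin{theorem}\label{t:2}
Assume {\rm(A1)--(A3)} of \cite{HSS}. Suppose that for one $L\in\N$ there are an event $\Gamma\in\cF_L$, on which $Z$ vanishes on $[0,L]$, and numbers $\gamma,\kappa>0$ and $\Phi\ge0$, such that for $\bar\mu$-a.e.\ $\eta$ and all $\mathcal G$-measurable $f$ with values in $[0,1]$,
\begin{equation}\label{e:H}
\P_\eta(\Gamma)\ge\gamma,\quad \E_\eta(\theta_L1_{\mathcal D}\mid\Gamma)\ge\kappa,\quad
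\big|\E_\eta(\theta_Lf\mid\Gamma)-\E_{\bar\mu}(\theta_Lf\mid\Gamma)\big|\le\Phi.
\end{equation}
If $\Phi<\kappa$, then $W_t/t$ converges $\P_\mu$-a.s.\ to a limit with finitely many values. If $2\Phi<\kappa$, then the limit is deterministic.
\end{theorem}

In \cite{HSS}, \eqref{e:H} is required for all large $L$, with $\Phi_L/\kappa_L\to0$, together with a moment bound on the exit time from the cone.

\subsection{Optimality}

\begin{theorem}\label{t:3}
\begin{itemize}
\item[(a)] There is a model with $d=1$ and $|J|\le2$ that satisfies {\rm(S1)--(S2)}, {\rm(M1)} and {\rm(M3)}, in which $V$ is not deterministic.
\item[(b)] Let $(\bar\eps_k)$ be non-increasing with $\sum_k\bar\eps_k=\infty$. There is a model with $d=1$ and $|J|\le2$, of the form described in {\rm(M3)} and with $\eps_k\le\bar\eps_k$ for all $k$, in which $Z_n/n$ a.s.\ does not converge.
\item[(c)] There is a stationary finite-valued field $\xi$ on $\Z^2\times\Z$ such that
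\begin{equation}\label{e:dec}
|\mathrm{Cov}(f,g)|\le Ce^{-c(\log r)^2},\qquad r\in\N,
\end{equation}
whenever $f,g$ take values in $[0,1]$, $f$ depends on $\xi$ at times $t\le0$, and $g$ depends on $\xi$ in a time interval of length $5r$ contained in $[r,\infty)$. On this field there is a uniformly elliptic walk with steps in $\{-2,\dots,2\}^2$, whose jump law at $(x,t)$ depends only on $\xi(x,t)$, such that $Z_n/n$ does not converge in probability, even to a random limit.
\end{itemize}
\end{theorem}

All three examples extend to higher dimensions by adding coordinates. Part (b) shows that the summability in (M3) cannot be weakened. Part (c) shows that the theorem of \cite{Al} has no analogue in $d\ge2$.

\section{Preparation}\label{s:prep}

\subsection{A Doeblin condition without the Markov property}

The construction of invariant measures from Banach limits and the Yosida--Hewitt decomposition \cite{YH} is classical; see \cite{Su}. We need the following form of it.

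\begin{proposition}\label{p:doeb}
Let $(S,\mathcal S,P)$ be a probability space, $\vartheta\colon S\to S$ a measurable map, and $\mathcal I:=\{B\in\mathcal S\colon\vartheta^{-1}B=B\}$. Suppose that there are a finite measure $\pi$ and $\eps,\delta>0$ such that
\begin{equation}\label{e:D0}
\limsup_{n\to\infty}P(\vartheta^{-n}A\mid B)\le1-\delta\quad\text{whenever }\pi(A)\le\eps,\ B\in\mathcal I,\ P(B)>0.
\end{equation}
Then $S$ is a finite disjoint union of sets $B_i\in\mathcal I$ of positive probability such that each $P(\cdot\mid B_i)$ agrees on $\mathcal I$ with an ergodic $\vartheta$-invariant probability measure.
\end{proposition}

\begin{proof}
Taking $A=B$ shows that $\pi(B)>\eps$ for every $B\in\mathcal I$ with $P(B)>0$. So there is a partition into such sets with a maximal number of cells. For a cell $B$, maximality implies that $P(\cdot\mid B)$ takes only the values $0$ and $1$ on $\mathcal I$.

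Let $\bar P(A)$ be a fixed Banach limit of the sequence $P(\vartheta^{-n}A\mid B)$. Then $\bar P$ is finitely additive and invariant, and equals $P(\cdot\mid B)$ on $\mathcal I$. Put
\[
Q(A):=\inf\Big\{\sum_j\bar P(A_j)\colon A_j\in\mathcal S,\ A\subset\bigcup_jA_j\Big\}.
\]
By Carath\'eodory's construction $Q$ is a measure on $\mathcal S$, and it is the largest measure below $\bar P$. If $S=\bigcup_jA_j$, then the complement of some finite subunion has $\pi$-measure at most $\eps$, so $\sum_j\bar P(A_j)\ge\delta$ by \eqref{e:D0}. Hence $Q(S)\ge\delta$. The measure $Q\circ\vartheta^{-1}$ is below $\bar P$, hence below $Q$. It has the same total mass as $Q$, so it equals $Q$. Finally, $Q$ vanishes on the sets of $\mathcal I$ that are null for $P(\cdot\mid B)$. Thus $Q/Q(S)$ is the required measure.
\end{proof}

\subsection{Linear growth implies a velocity}

We identify a c\`adl\`ag path $Z$ with $Z_0=0$ with its sequence of increments $X=(X_n)_{n\ge0}$, where $X_n:=(Z_{n+t}-Z_n)_{t\in[0,1]}$. Discrete-time paths are taken piecewise constant. From now on $\vartheta$ is the shift of $X$. The next lemma is probably folklore.

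\begin{lemma}\label{l:lin}
Let $Q$ be an ergodic shift-invariant law for $X$. If $Z_t=O(t)$ a.s., then $Z_t/t$ converges a.s.\ to a constant.
\end{lemma}

\begin{proof}
By ergodicity there is a constant $c>\limsup|Z_t|/t$. So for some $K$ the event $A:=\{|Z_t|\le K+ct\ \forall\,t\}$ has positive probability. Work under $Q(\cdot\mid A)$, and let $0=n_0<n_1<\dots$ be the times at which $\vartheta^nX\in A$. Then
\begin{equation}\label{e:lin}
|Z_t-Z_{n_j}|\le K+c(t-n_j),\qquad t\ge n_j.
\end{equation}
By Kac's lemma $n_1$ is integrable, and by \eqref{e:lin} so is $Z_{n_1}$. The first-return map is ergodic, so $n_j/j$ and $Z_{n_j}/j$ converge to constants. In particular $n_{j+1}/n_j\to1$, and \eqref{e:lin} gives $Z_t/t\to w$ for a constant $w$. This event is invariant and has positive $Q$-probability, hence $Q$-probability $1$.
\end{proof}

The events $\{Z_t=O(t)\}$ and $\{Z_t/t\to w\}$ are invariant. Combining the two results therefore gives the following.

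\begin{proposition}\label{p:lln}
If the law of $X$ satisfies \eqref{e:D0} and $Z_t=O(t)$ a.s., then $Z_t/t$ converges a.s.\ to a limit with finitely many values.
\end{proposition}

\section{Proof of Theorem \ref{t:1}}\label{s:p1}

\begin{proposition}\label{p:key}
Under the assumptions of Theorem~\ref{t:1} there are $\eps,\delta>0$ such that
\begin{equation}\label{e:D}
\limsup_{n\to\infty}\P(\cZ_n\in A\mid B)\le1-\delta\quad\text{whenever }\nu(A)\le\eps,\ B\in\sigma(Z),\ \P(B)>0.
\end{equation}
\end{proposition}

In each of the three cases we will find a function $\psi$ with $\limsup_{\nu(A)\to0}\psi(A)<1$ such that
\begin{equation}\label{e:psi}
\limsup_{n\to\infty}\P(B\cap\{\cZ_n\in A\})\le\P(B)\,\psi(A)
\end{equation}
for all $B$ in an algebra that generates a $\sigma$-algebra containing $\sigma(Z)$. By approximation of $B$ in measure, \eqref{e:psi} extends to $\sigma(Z)$, which gives \eqref{e:D}.

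\subsection{Cone-mixing}

Let $B\in\sigma(Z_0,\dots,Z_b)$ and $n\ge b$. Apply (M1) to the event $\bigcup_{|x|\le R}\{\cZ\circ\theta_{x,L}\in A\}$. This gives
\[
\P(B\cap\{\cZ_{n+L}\in A\})\le\P(B)\big(\phi+(2R+1)^d\nu(A)\big).
\]

\subsection{Spectral gap}

We derive an inequality of Lasota--Yorke type \cite{LY}. Let $\cF_n$ be generated by $(\eta_t)_{t\le n}$ and $(Y_j)_{j<n}$. Fix $b\ge0$ and $B\in\cF_b$ with $\P(B)>0$. Put
\[
c_n:=\sup\big\{\E[g(\theta_{Z_n}\eta_n)\mid B]\colon g\ge0,\ \|g\|_{L^2(\mu)}\le1\big\},
\]
where $\theta_x$ is the space shift, and
\[
K_L:=\sum_{x\in\Z^d}\P(N_0+\dots+N_{L-1}\ge|x|)\le CL^d.
\]
Since $(N_j)$ is independent of $\eta$, summing over the possible positions gives $c_n\le K_n/\P(B)<\infty$. For $n\ge b$, the sum $N_n+\dots+N_{n+L-1}$ is independent of $\eta$ and $\cF_n$. So, for $g$ as above,
\begin{align*}
\E[g(\theta_{Z_{n+L}}\eta_{n+L})\mid B]
&\le\sum_x\P(N_0+\dots+N_{L-1}\ge|x|)\,\E\big[P_L(g\circ\theta_x)(\theta_{Z_n}\eta_n)\mid B\big]\\
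&\le K_L\big(1+Ce^{-\gamma L}c_n\big).
\end{align*}
In the last step we used $P_Lh\le\mu(h)+|P_Lh-\mu(h)|$ with $h=g\circ\theta_x$. Choose $L$ with $CK_Le^{-\gamma L}\le\frac12$. Then $c_{n+L}\le K_L+c_n/2$, so $\limsup_nc_n\le2K_L$.

By the Markov property, $\P(\cZ_n\in A\mid\cF_n)=g_A(\theta_{Z_n}\eta_n)$, where $g_A(\eta_0):=\P(\cZ\in A\mid\eta_0)$. Since $\mu(g_A^2)\le\nu(A)$, \eqref{e:psi} holds with $\psi(A)=2K_L\nu(A)^{1/2}$.

\subsection{Summable approximation}

Comparison with finite-range models along dyadic scales is also used in \cite{CP}, where it relies on monotonicity. Here we use all the scales simultaneously.

\subsubsection{A hybrid environment}

Put $r_k:=2^{k+2}$ and $J_k(x,t):=J_k\circ\theta_{x,t}$. Fix $k_0,n\in\N$, and let
\[
\ell(t):=\min\{k\ge k_0\colon|t-n|\le r_{k+1}\},\qquad\hat J(x,t):=J_{\ell(t)}(x,t).
\]
Then
\begin{equation}\label{e:range}
\text{if }|t-n|\ge r_{k_0},\ \ \hat J(\cdot,t)\text{ depends only on the }\omega_s\text{ with }|s-t|\le|t-n|/4.
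\end{equation}
Let $\hat Z$ be the walk from $(0,0)$ driven by $\hat J$. Put $t_{k_0}:=n+r_{k_0}$, put $t_k:=(n-r_k)\vee0$ for $k>k_0$, and let $x_k:=\hat Z_{t_k}$. During $[t_{k+1},t_k)$, which has length at most $4r_k$, the walk $\hat Z$ is driven by $J_k$.

For $k\ge k_0$ define
\[
\Lambda_k(x):=\{(y,t)\colon|y-x|\le22mr_k,\ |t-n|\le r_{k+1}\}.
\]
Let $E_k(x)$ be the event that $J_k=J_{k+1}$ on $\Lambda_k(x)$, and that every $J_k$-walk started in $\Lambda_k(x)$ stays within $4mr_k$ of its starting site for $4r_k$ steps. This event occurs if $J_k=J=J_{k+1}$ on $\{|y-x|\le26mr_k,\ |t-n|\le6r_k\}$ and the $J$-walks from $\Lambda_k(x)$ obey the same bound. Covering by a bounded number of boxes, we get
\[
p_k:=\P(E_k(x)^c)\le C(\eps_k+\eps_{k+1}+f_{k+4}).
\]
The number $p_k$ does not depend on $x$, $n$ or $k_0$. We choose $k_0$ with $\sum_{k\ge k_0}p_k\le\frac14$.

The event $E_k(x)$ depends only on the $\omega_s$ with $s>n-3r_k$. By \eqref{e:range}, $x_{k+2}$ depends only on the $\omega_s$ with $s\le n-3r_k$. Hence, for $G:=\bigcap_{k\ge k_0}E_k(x_{k+2})$ and $B\in\sigma(\omega_s\colon s\le b)$,
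\begin{equation}\label{e:G}
\P(B\setminus G)\le\tfrac14\P(B)+\sum_{k\ge k_0\colon n-3r_k<b}p_k.
\end{equation}
The last sum tends to $0$ as $n\to\infty$.

\subsubsection{Agreement of the walks}

Let $\hat\cZ(y)$ be the analogue of $\cZ\circ\theta_{y,t_{k_0}}$ for the field $\hat J$.

\begin{lemma}\label{l:agree}
Almost surely on $G$, $\cZ_{t_{k_0}}=\hat\cZ(x_{k_0})$ and $|x_{k_0}-x_{k_0+1}|\le4mr_{k_0}$.
\end{lemma}

\begin{proof}
We first show by downward induction on $k\ge k_0$ that
\begin{equation}\label{e:ind}
|\hat Z_t-x_{k+1}|\le4mr_k\quad\text{for }t\in[t_{k+1},t_k].
\end{equation}
This is trivial for large $k$, when $t_k=0$. If it holds for $k+1$, then $|x_{k+1}-x_{k+2}|\le8mr_k$. So $(x_{k+1},t_{k+1})\in\Lambda_k(x_{k+2})$, and $E_k(x_{k+2})$ gives \eqref{e:ind}.

It follows that $|x_{k+2}-x_{k+3}|\le16mr_k$, so the boxes $\Lambda_k(x_{k+2})$ increase with $k$. On the $k$-th box we therefore have $J_k=J_{k+1}=J_{k+2}=\cdots$. Since $J_i\to J$ a.s.\ at every site, by the Borel--Cantelli lemma,
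\begin{equation}\label{e:agree}
J_k=J\quad\text{on }\Lambda_k(x_{k+2}),\qquad k\ge k_0.
\end{equation}
During $[t_{k+1},t_k]$ the walk $\hat Z$ is within $12mr_k$ of $x_{k+2}$. Hence $\hat Z=Z$ on $[0,t_{k_0}]$.

Summing \eqref{e:ind} gives $|x_{k_0}-x_{k+2}|\le16mr_k$. Take $(y,t)\in(x_{k_0},t_{k_0})+\mathcal C$, and any $k\ge k_0$ with $t\le n+r_{k+1}$. Then $|y-x_{k+2}|\le18mr_k$, so the $J_k$-walk from $(y,t)$ stays in $\Lambda_k(x_{k+2})$ until time $n+r_{k+1}$. By \eqref{e:agree}, so does the $J$-walk. Thus at every time $s\ge t$ the $J$-walk from $(y,t)$ is in $\Lambda_{\ell(s)}(x_{\ell(s)+2})$, where $J(\cdot,s)=\hat J(\cdot,s)$. So it coincides with the $\hat J$-walk.
\end{proof}

\subsubsection{Proof of \eqref{e:psi}}

By \eqref{e:range}, $\hat\cZ(y)$ depends only on the $\omega_s$ with $s>n$, and $x_{k_0+1}$ only on those with $s<n$. The law $\pi$ of $\hat\cZ(y)$ does not depend on $y$ or $n$. For $n\ge b$, sum over the possible values of $x_{k_0}-x_{k_0+1}$ in Lemma~\ref{l:agree} to get
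\[
\P(B\cap G\cap\{\cZ_{n+r_{k_0}}\in A\})\le(8mr_{k_0}+1)^d\,\P(B)\,\pi(A).
\]
The law of every $\cZ_n$ is absolutely continuous w.r.t.\ $\nu$, because $Z_n$ takes countably many values. So removing a $\nu$-null set from $A$ does not change the left side, and we may replace $\pi$ by its absolutely continuous part $\pi_{\rm ac}$. Together with \eqref{e:G}, this gives \eqref{e:psi} with $\psi=\frac14+(8mr_{k_0}+1)^d\pi_{\rm ac}$. Proposition~\ref{p:key} is proved.

\subsection{Conclusion}

The sequence $\vartheta^nX$ is the same function of $\cZ_n$ as $X$ is of $\cZ$. So \eqref{e:D} implies \eqref{e:D0}, with $\pi$ the law of $X$. By (S2) and Proposition~\ref{p:lln}, $V$ exists and takes finitely many values. Write $V(x,n):=V\circ\theta_{x,n}$, and note that $V=V(Z_n,n)$.

\medskip\noindent\underline{Case (a)}: Let $B:=\{V=v\}$ have positive probability, and put $h(x,n):=\P(V(x,n)=v\mid\xi)$. By L\'evy's zero-one law,
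\[
h(Z_n,n)=\P(B\mid\xi,(Y_i)_{i<n})\to1_B.
\]
Ellipticity gives $1-h(x,n)\ge\kappa(1-h(x+e,n+1))$. Therefore, for each fixed $j$,
\[
\P\big(V(Z_n+je,n+j)\ne v\mid\xi,(Y_i)_{i<n}\big)\le\kappa^{-j}(1-h(Z_n,n))\to0\quad\text{on }B.
\]
The event $\{V(je,j)=v\text{ for }0\le j\le M\}$ has the form $\{\cZ\in A_M\}$, and we have just shown that $\P(\cZ_n\in A_M\mid B)\to1$. By \eqref{e:D}, $\nu(A_M)>\eps$ for all $M$. So $V(je,j)=v$ for all $j\ge0$ with positive probability. Ergodicity under $\theta_{e,1}$ forces $\P(V=v)=1$.

\medskip\noindent\underline{Case (b)}: The sequence $(V(x,0))_{x\in\Z}$ is stationary and non-decreasing, hence a.s.\ constant in $x$. Then also $V=V(J,1)=V(0,1)$. So $V$ is invariant under all shifts, and is deterministic. \qed

\section{Proof of Theorem \ref{t:2}}

We work under $\P_{\bar\mu}$, which suffices by (P1). For a measurable set $A$ of increment sequences, put
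\[
\pi(A):=\E_{\bar\mu}\big(\theta_L1_{\mathcal D\cap\{X\in A\}}\mid\Gamma\big).
\]
The total mass of $\pi$ is at least $\kappa$. Conditioning on $(Y_j)_{j>L}$, which is independent of $\xi$ and $\Gamma$, extends the last bound in \eqref{e:H} to $\mathcal G\vee\sigma(Y)$-measurable $f$. By (P3) it then applies to $1_{\mathcal D\cap\{X\in A\}}$. On $\Gamma$ we have $Z_L=0$, and so $\vartheta^LX=\theta_LX$. Hence (P2) and the Markov property give, for all $n$,
\begin{equation}\label{e:low}
\P_{\bar\mu}(\vartheta^{n+L}X\in A\mid\cF_n)\ge\gamma(\pi(A)-\Phi)\quad\text{a.s.}
\end{equation}

Let $\eps:=(\kappa-\Phi)/2>0$. If $\pi(A)\le\eps$, then \eqref{e:low} applied to $A^c$ bounds the left side of \eqref{e:low} from above by $1-\gamma\eps$. Approximating $B$ by events in $\bigcup_n\cF_n$, we obtain \eqref{e:D0}.

For invariant $A$, the left side of \eqref{e:low} converges to $1_A(X)$. So an invariant set with $\pi(A)>\Phi$ has probability $1$. This applies to $\{Z_t=O(t)\}$, which carries all the mass of $\pi$. Proposition~\ref{p:lln} now gives the first claim. If $2\Phi<\kappa$, then for every invariant $A$ one of $\pi(A)$ and $\pi(A^c)$ exceeds $\Phi$. So all invariant events are trivial, which gives the second claim. \qed

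\section{Proof of Theorem \ref{t:3}}\label{s:p3}

Counterexamples to the LLN with slower mixing, or in static environments, were given in \cite{BHT,BZZ}.

\subsection{Parts (a) and (b)}

Let $(\chi_t)_{t\in\Z}$ be i.i.d.\ uniform on $\{0,1\}$. Call $(x,t)$ \emph{even} or \emph{odd} according to the parity of $x+\chi_t$. These parities form a stationary field that is i.i.d.\ in time. Let $g_t\in\{-1,0\}$ be congruent to $\chi_t+\chi_{t+1}+1$ modulo $2$. The $g_t$ are i.i.d.\ with mean $-\frac12$. A step $g_t\pm1$ at time $t$ preserves the parity of the site, and a step $g_t$ changes it. Taking steps $g_t+1$ from even sites and $g_t-1$ from odd sites partitions $\Z\times\Z$ into \emph{tracks}.

If the walk always follows its track, then $J(\cdot,t)$ is a function of the parities at times $t$ and $t+1$. So (M1) and (M3) hold, while $V=-\frac12\pm1$ with equal probabilities. This proves (a).

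For (b), attach to the sites i.i.d.\ lengths $\ell$, independent of $\chi$, with $\P(\ell=2^k)=c_0\bar\eps_k4^{-k}$ for $k\ge0$, and $\ell=0$ otherwise. For small $c_0$ we have $\E\ell<1$, while $\E\ell^2=\infty$. A site is \emph{covered} if, for some $s\ge0$, the site $s$ steps earlier on its track has $\ell>s$. The walk follows its track from covered sites, and takes the step $g_t$ from the other sites.

Define $J_k$ in the same way, ignoring the lengths larger than $2^k$. The box $\Delta_k$ meets $O(2^k)$ tracks. On each of them there are $O(2^j)$ sites from which a length $2^j>2^k$ can cover a site of $\Delta_k$. So, for small $c_0$,
\[
\eps_k\le C2^k\sum_{j>k}2^jc_0\bar\eps_j4^{-j}\le\bar\eps_k.
\]

Put $Z'_t:=Z_t-\sum_{s<t}g_s$. In these coordinates the tracks are lines of slope $\pm1$. The walk follows a track up to the first uncovered site, pauses for one step, and continues on a track of the opposite slope. Both $Z'_t+t$ and $Z'_t-t$ are monotone, and both change at a pause, so each new track has not been visited before. Hence the times $H_1,H_2,\ldots\ge1$ spent on successive tracks are i.i.d. They are finite because $\E\ell<1$. We have $H_1>n$ if the site $s$ steps before the origin on its track has $\ell\ge s+n$, for some $s\ge0$. Therefore
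\[
\E H_1\ge\tfrac12\sum_{n\ge1}\sum_{s\ge0}\P(\ell\ge s+n)\ge\tfrac14\E\ell^2=\infty.
\]

Let $T_n:=H_1+\dots+H_n$. We claim that a.s.\ $H_{n+1}>T_n$ for infinitely many even and infinitely many odd $n$. Facts of this type go back to Kesten \cite{Ke}; here is a proof. Put $a(u):=\P(H_1>u)$ and $M(u):=\int_0^ua=\E(H_1\wedge u)$, so that $M(u)\to\infty$. Consider the event $\sum_na(T_n)<\infty$. By the conditional Borel--Cantelli lemma, on this event $H_{n+1}\le T_n$ eventually. Moreover, on this event
\[
\sum_na(T_n)\frac{H_{n+1}\wedge T_n}{M(T_n)}<\infty,
\]
because the $n$-th term has conditional mean $a(T_n)$. By concavity,
\[
\log M(T_{n+1})-\log M(T_n)\le a(T_n)H_{n+1}/M(T_n).
\]
So $M(T_n)$ stays bounded, which is impossible. Thus $\sum_na(T_n)=\infty$ a.s. The terms are non-increasing, so the sums over even and over odd $n$ both diverge. The conditional Borel--Cantelli lemma gives the claim.

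By the claim, a limit of $Z'_t/t$ would have to equal both $1$ and $-1$. Since $t^{-1}\sum_{s<t}g_s\to-\frac12$, this proves (b).

\subsection{Part (c)}

The position of the walk relative to a hidden moving grid stores one bit at each scale. The bit at the lowest scale determines the vertical drift. Rare bursts overwrite the lower bits with a higher one, and in doing so they correct the errors caused by ellipticity. The grid is forgotten quickly, but the bits are not. The idea of hierarchical error correction is due to G\'acs \cite{Ga}.

\subsubsection{Construction}

Put
\[
\lambda_j:=10^{2^j},\quad\tau_j:=3^{\lambda_j}\quad(j\ge0),\qquad s_0:=1,\quad s_j:=\tau_{j-1}^2,\quad q_j:=\tau_j^{-1/2}\quad(j\ge1).
\]
Each term of the sequence $s_0,\tau_0,s_1,\tau_1,\dots$ is odd and divides the next. For $y\in\Z$, let $b_j(y)\in\{-1,0,1\}$ be the step from $y$ towards the nearest multiple of $s_j$. The map $y\mapsto y+b_j(y)$ is odd and non-decreasing, and $b_0\equiv0$.

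Independently for each $j\ge1$ and $t\in\Z$, with probability $q_j$ a \emph{$j$-burst} occupies $[t,t+s_j)$. Let $K_t$ be the highest level of a burst that occupies time $t$, and $K^j_t$ the highest such level not exceeding $j$. Both are $0$ if there is no such burst. Since $\sum_jq_js_j<\infty$, $K_t$ is finite.

Let $\Theta_0$ be a consistent family of uniform residues modulo $2s_j$, $j\ge0$. Let $\Theta_{t+1}=\Theta_t+U_t$ for $t\in\Z$, with $U_t$ i.i.d.\ uniform on $\{0,1\}$. The bursts, $\Theta_0$ and $U$ are independent. The environment is the stationary field
\[
\xi(x,t):=\big(U_t+b_{K_t}(y),\,(-1)^y\big),\qquad y:=x_1-\Theta_t.
\]
Each time is \emph{noisy} with probability $\kappa:=\tau_1^{-3}$, independently of everything else. At a noisy time the walk takes a uniform step in $\{-2,\dots,2\}^2$. Otherwise it takes the step $\xi(Z_t,t)$. This walk is uniformly elliptic. Write $Z=(Z^1,Z^2)$ and $y_t:=Z^1_t-\Theta_t$. Then $y_t$ changes by at most $3$ at a noisy time, and by $b_{K_t}(y_t)$ at other times.

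\subsubsection{Proof of \eqref{e:dec}}

Let $r\ge2$, and choose $j$ with $s_j^3\le r<s_{j+1}^3=\tau_j^6$. Replace $K_t$ by $K^j_t$ in the time interval on which $g$ depends. This changes $g$ with probability at most
\[
\sum_{i>j}q_i(5r+1+s_i)\le C\,3^{6\lambda_j-\lambda_j^2/2}\le Ce^{-c(\log r)^2}.
\]
The modified $g$ depends only on $\Theta_r$ modulo $2s_j$, on $(U_t)_{t\ge r}$, and on bursts that start at positive times. The function $f$ depends only on $(\Theta_t)_{t\le1}$ and on bursts that start at times $t\le0$. Given the latter data, $\Theta_r$ modulo $2s_j$ is at total variation distance at most
\[
2s_j\cos^{r-1}(\pi/2s_j)\le Cre^{-cr^{1/3}}
\]
from the uniform law, by Fourier inversion. This proves \eqref{e:dec}.

\subsubsection{Error correction}

Define random maps of $\N_0=\{0,1,\dots\}$ by
\[
F^j_t(u):=\begin{cases}u+3&\text{if $t$ is noisy},\\ u+b_{K^j_t}(u)&\text{otherwise.}\end{cases}
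\]
They are non-decreasing and commute with adding $s_j$. Moreover,
\begin{equation}\label{e:mono}
F^j_t(u)\le F^{j-1}_t(u)\quad\text{for }u<s_j/2,
\end{equation}
because there $u+b_j(u)=(u-1)^+$. An \emph{$F^j$-orbit} is a sequence with $u_{t+1}=F^j_t(u_t)$. A \emph{$j$-interval} is a time interval of length $\tau_j$. We call a $j$-interval
\begin{itemize}
\item \emph{safe} if on it every $F^j$-orbit that starts in $[0,s_j/4]$ stays in $[0,0.45s_j]$ and ends in $[0,s_j/4]$;
\item \emph{good} (for $j\ge1$) if on it every $F^j$-orbit that starts in $[0,0.45s_j]$ stays below $s_j/2$ and ends in $[0,s_{j-1}/4]$.
\end{itemize}

\begin{lemma}\label{l:safe}
A $j$-interval fails to be safe with probability $p_j\le\tau_{j+1}^{-2}$, and fails to be good with probability at most $2/\tau_j$.
\end{lemma}

\begin{proof}
A $0$-interval without noisy times is safe, so $p_0\le\kappa\tau_0\le\tau_1^{-2}$. Let $j\ge1$ and assume the bound on $p_{j-1}$. Split a $j$-interval into $(j-1)$-intervals, called \emph{blocks}, and let $N$ be the number of unsafe blocks.

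Consider an $F^{j-1}$-orbit and an upper bound for it of the form $is_{j-1}+s_{j-1}/4$, $i\in\N_0$. By monotonicity and periodicity, a safe block preserves this bound from one end to the other, and in between exceeds it by at most $s_{j-1}/5$. An unsafe block raises the bound by at most $3\tau_{j-1}$, which is a multiple of $s_{j-1}$. So an $F^{j-1}$-orbit started at a block boundary never rises above its starting point by more than
\begin{equation}\label{e:rise}
2s_{j-1}+3N\tau_{j-1}\le\begin{cases}0.04s_j&\text{if }N=0,\\0.19s_j&\text{if }N\le\tau_{j-1}/20.\end{cases}
\end{equation}
By \eqref{e:mono}, as long as it stays below $s_j/2$ it dominates the $F^j$-orbit with the same starting point.

Now split the $j$-interval into pieces of length $s_j$; their endpoints are block boundaries. Call a piece a \emph{reset} if a $j$-burst starts at its left end and at most a fraction $\frac18$ of each of its final segments is noisy. In a reset, an $F^j$-orbit that stays below $s_j/2$ satisfies $u_{t+1}=(u_t+a_t)^+$, with $a_t=3$ at noisy times and $a_t=-1$ otherwise. The sum of the $a_t$ over a final segment of length $n$ is at most $-n/2$. Hence the orbit is at $0$ at the end of the piece.

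Apply \eqref{e:rise} from the beginning of the interval, and again from the end of a reset. We find that an interval containing a reset is safe if $N\le\tau_{j-1}/20$. If $N=0$ it is also good, since after the reset the orbit is at most $s_{j-1}/4$ at every block boundary.

By the maximal ergodic inequality, a piece is a reset with probability at least $q_j(1-8\kappa)\ge q_j/2$, independently of the other pieces. So there is no reset with probability at most
\[
\exp(-q_j\tau_j/2s_j)\le e^{-\tau_{j-1}}.
\]
Bursts of level less than $j$ are no longer than a block. So the events that the even-numbered blocks are safe are independent, and likewise for the odd-numbered blocks. Since $\tau_jp_{j-1}\le1/\tau_j$,
\[
p_j\le2\tau_j^{-\tau_{j-1}/40}+e^{-\tau_{j-1}}\le3e^{-\tau_{j-1}}\le3^{-2\lambda_{j-1}^4}=\tau_{j+1}^{-2},
\]
where we used $\lambda_{j-1}\ge10$. Finally, the interval fails to be good with probability at most $\tau_jp_{j-1}+e^{-\tau_{j-1}}\le2/\tau_j$.
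\end{proof}

\subsubsection{Failure of the law of large numbers}

Fix a large $k$ and put $T:=\tau_k^2$. Let $\zeta_k:=1$ if $y_0$ is within $s_k/4$ of $0$ modulo $2s_k$, let $\zeta_k:=-1$ if it is within $s_k/4$ of $s_k$, and let $\zeta_k:=0$ otherwise. Then $\P(\zeta_k\ne0)\to\frac12$ as $k\to\infty$.

Condition on $\Theta_0$ with $\zeta_k\ne0$. Let $y^*\in\{0,s_k\}$ be the corresponding residue, so that $(-1)^{y^*}=\zeta_k$. Let $D_t$ be the distance from $y_t$ to $y^*$ modulo $2s_k$. With probability $1-o(1)$ as $k\to\infty$, no burst of level greater than $k$ meets $[0,T)$, and all the $k$-intervals $[i\tau_k,(i+1)\tau_k)$ in $[0,T)$ are safe. On this event $D_{t+1}\le F^k_t(D_t)$, and hence $D_t\le0.45s_k$, for all $t<T$.

Given $t\in[2\tau_k,T)$, consider consecutive intervals of lengths $\tau_k,\tau_{k-1},\dots,\tau_1$, the last of which ends at $t$. Suppose in addition that they are all good. By \eqref{e:mono}, $D$ is then at most $s_{j-1}/4$ at the end of the interval of length $\tau_j$, for $j=k,\dots,1$. So $D_t=0$. Lemma~\ref{l:safe} gives
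\[
\P(D_t\ne0\text{ or $t$ is noisy}\mid\Theta_0)\le\sum_{j\ge1}2/\tau_j+\kappa+o(1)\le\tfrac16.
\]
Outside this event $\zeta_k(Z^2_{t+1}-Z^2_t)=1$, and this quantity is always at least $-2$. So its conditional mean is at least $\frac12$. Summing over $t$, we obtain
\begin{equation}\label{e:corr}
\liminf_{k\to\infty}\ \E\big[\zeta_k\,Z^2_{\tau_k^2}/\tau_k^2\big]\ge\tfrac14.
\end{equation}

On the other hand, counting residues shows that $|\E(\zeta_k\mid\Theta_0\bmod2s_i)|\le2s_i/s_k$ for $i<k$. These residues generate $\sigma(\Theta_0)$, so $\E(\zeta_kV)\to0$ for every bounded random variable $V$. By \eqref{e:corr}, $Z^2_n/n$ cannot converge in probability. \qed

\section{Examples}\label{s:ex}

Consider a continuous-time walk on $\Z^d$ with bounded rates and bounded jumps, whose rates depend on a stationary translation-invariant environment $\eta$ within a bounded distance. Construct it from a single Poisson clock with i.i.d.\ uniform marks, shared by all starting points and independent of $\eta$. The displacement in any time interval is at most a constant times the number of rings. This gives (S2) and the bound on $J$ in (M2), and it extends the LLN from integer to real times. Since the clock may be silent for a unit of time, the ellipticity in Theorem~\ref{t:1}(a) holds with $e=0$.

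\medskip\noindent{\bf 1. Environments with a spectral gap.}
If $\eta$ is Markovian with a spectral gap, then (M2) holds. So every such walk has a deterministic velocity, in every dimension and with no smallness condition. This covers the East and Fredrickson--Andersen models in equilibrium, whose gaps are positive \cite{CMRT}.

\medskip\noindent{\bf 2. Graphical constructions.}
Suppose that $\eta$ is a translation-covariant function of the Poisson processes of a graphical construction. Let $\eta^{(r)}$ be built from the same processes, starting from a fixed constant configuration at time $-r$, and put
\[
\delta(r):=\sup_{t\ge0}\P\big(\eta_t(0)\ne\eta^{(r)}_t(0)\big).
\]
Let $J_k$ be the displacement during $(0,1]$ in $\eta^{(2^k)}$. Conditioning on the clock and summing over the sites that can be inspected gives $\P(J_k\ne J)\le C\delta(2^k)$. So $\eps_k\le C2^{k(d+1)}\delta(2^k)$, and (M3) holds whenever $\sum_rr^d\delta(r)<\infty$.

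Take for $\eta$ the supercritical contact process in its upper invariant measure, and start $\eta^{(r)}$ from full occupancy. By duality, $\delta(r)$ is the probability that the infection from one site survives until time $r$ but later dies out. This decays exponentially \cite[Part I, Theorem 2.30]{Li}. So every such walk has a deterministic velocity, for every $d$ and every supercritical infection rate. For $d\ge2$, the earlier results use monotonicity properties of the walk \cite{BH}, or a large infection rate or a slow walk \cite{Be}.

\medskip\noindent{\bf What remains open.}
The field in Theorem~\ref{t:3}(c) decouples in time, as required in \cite{Al,BHT}, but it is not mixing in space. We do not know whether polynomial decoupling in all space-time directions implies a LLN when $d\ge2$. Theorem~\ref{t:1} does not contain the one-dimensional theorems of \cite{Al,BHT}, which assume only a covariance bound and also give a rate of convergence. Nor does it treat conservative environments such as the exclusion process.

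\end{document}
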